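\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\Coh}{\mathrm{H}}
\newcommand{\KX}{\mathrm{K}_X}
\newcommand{\Par}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\slr}{\mathfrak{sl}_r}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Av}{\mathbf{E}}

\begin{document}

\baselineskip=15pt

\title[Isomonodromic deformations and general bundles]{Isomonodromic deformations and general vector bundles of arbitrary rank}
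\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Biswas, Heu and Hurtubise proved that a general isomonodromic deformation of an irreducible logarithmic connection of rank two has a very stable underlying bundle. We determine all the algebraic conditions that hold identically along the isomonodromic deformation of an irreducible logarithmic connection of any rank $r$, in genus at least $200r^2$. After projectivization, its Zariski closure contains every deformation of the monodromy inside the algebraic monodromy group, the local types being fixed. When this group is $\PGL_r$, the underlying bundles are Zariski dense in the moduli of pointed curves with a projective bundle. We also prove very stability for holomorphic connections with monodromy group $\mathrm{PSO}_r$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $E$ be a holomorphic vector bundle of rank $r\geq 2$ on a compact Riemann surface $X$ of genus $g\geq 2$. It is \emph{very stable} if zero is the only nilpotent element of $\Coh^0(X,\mathrm{End}(E)\otimes\KX)$. This condition depends only on $\mathbb P(E)$. Laumon showed that it is Zariski open, that it implies stability, and that a general bundle satisfies it \cite{La}.

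Let $D\subset X$ be a set of $n\geq0$ points, and let $\delta$ be a logarithmic connection on $E$ singular over $D$. The universal isomonodromic deformation of $(X,D,E,\delta)$ is a family $(X_t,D_t,E_t,\delta_t)$ parametrized by the Teichm\"uller space $\Par=\mathrm{Teich}_{g,n}$ (see \cite{CH}). The parameters $t$ for which $E_t$ is not very stable form a closed analytic subset $\Par^{nil}$. The following theorem strengthens an earlier one of Heu on stability \cite{He}.

\begin{theorem}[\cite{BHH}]
If $r=2$ and $\delta$ is irreducible, then $\Par^{nil}\neq\Par$.
\end{theorem}

For irreducible $\delta$ of higher rank, Landesman and Litt proved that the general $E_t$ is semistable if $r<2\sqrt{g+1}$, and that some bound on $r$ is necessary \cite{LL1}. Ramirez-Cote obtained parabolic stability for $r<2\sqrt g$, and lists very stability as open in every rank $r\geq3$ \cite{RC}. Semistability, stability and very stability are instances of Zariski open conditions, so one may ask more generally:

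\emph{Which algebraic conditions can hold identically along a universal isomonodromic deformation?}

Let $\M$ be the algebraic stack of smooth $n$-pointed curves of genus $g$ equipped with a $\PGL_r$-bundle and a logarithmic connection. The members of a universal isomonodromic deformation form a \emph{leaf} in $\M$. Let $G\subset\PGL_r$ be the Zariski closure of the projective monodromy group of $\delta$. Denote by $\M(\delta)\subset\M$ the set of connections obtained from $\mathbb P(E,\delta)$ by deforming the pointed curve, and deforming the monodromy inside $G$, while keeping the germs at the poles fixed. The precise definition is in Section \ref{s:data}. Our main result answers the question in large genus.

\begin{theorem}\label{thm1}
Let $\delta$ be irreducible, with arbitrary residues, and let $g\geq200r^2$. Then the leaf of $\mathbb P(E,\delta)$ has the same Zariski closure in $\M$ as $\M(\delta)$.
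\end{theorem}

For the largest monodromy group, this says that the bundles $E_t$ are as general as they can be.

\begin{theorem}\label{thm2}
Let $G=\PGL_r$ and $g\geq200r^2$. Then the triples $(X_t,D_t,\mathbb P(E_t))$ are Zariski dense in the moduli stack of $n$-pointed curves of genus $g$ with a projectivized bundle of rank $r$ and degree $\deg E$. Thus every nonempty Zariski open condition on such triples holds outside a proper closed analytic subset of $\Par$.
\end{theorem}

For other groups, Theorem \ref{thm1} turns very stability into a question about $G$.

\begin{theorem}\label{thm3}
Let $\delta$ be irreducible and $g\geq200r^2$. Then $\Par^{nil}\neq\Par$ if and only if some member of $\M(\delta)$ has a very stable bundle. This is the case for $G=\PGL_r$. If $D=\emptyset$, the following also hold.
\begin{enumerate}
\item For connected $G$, we have $\Par^{nil}\neq\Par$ if and only if a general $G$-bundle of the topological type of $\delta$, on a general curve, induces a very stable bundle of rank $r$.
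\item If $G=\mathrm{PSO}_r$ with $r\geq3$, then $\Par^{nil}\neq\Par$.
\item If $G$ lies in the image of $\mathrm{Sp}_r$ $(r\geq4)$, of $\mathrm G_2$ $(r=7)$, of $\mathrm F_4$ $(r=26)$ or of $\mathrm{Spin}_{2m+1}$ $(r=2^m\geq4)$, then $\Par^{nil}=\Par$.
\end{enumerate}
\end{theorem}

The genus hypothesis in Theorem \ref{thm1} cannot be dropped. The examples of \cite[Corollary 1.3.3]{LL1} have infinite monodromy and a finite mapping class group orbit, so their leaves are algebraic by \cite{CH}. Their rank is at most exponential in $g$ (see \cite{RC}). We do not know the true threshold, and we have not optimized the constant $200$.

The proof has two parts. In Section \ref{s:nodal} we pinch a simple loop and show that the closure of a leaf is preserved by certain twist flows of Goldman \cite{Go}. This uses expansions of the kind found by Jimbo for the sixth Painlev\'e equation \cite{Ji}, and the local model for sheaves at a node studied by Faltings \cite{Fa}. In Section \ref{s:orbits} we show that these flows span all directions. We average over the components of a mapping class group orbit closure, in the manner of the entropy proofs of de Finetti's theorem, using the random subproducts of \cite{BLS}. The deep input is the theorem of Landesman and Litt on finite orbits \cite{LL2}. The passage from Dehn twists to flows goes back to Goldman and Xia, see \cite{GX}. Orbit closures were studied for $\mathrm{SL}_2$ in \cite{GT}, and for free groups of large rank in \cite{CDM}.

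\section{Isomonodromic deformations}

From now on $\delta$ is irreducible. Then $G$ is reductive and has no nonzero invariant in $\slr$. Write $\g=\fz\oplus\fs\subset\slr$ for its Lie algebra, with $\fz$ the center and $\fs$ semisimple. Orthogonality in $\g$ refers to the trace form, which is nondegenerate.

\subsection{Monodromy data}\label{s:data}

Remove from $X$ small open discs $\Delta_1,\dots,\Delta_n$ around the points of $D$. Call the resulting surface $\Sigma$, and put $\pi=\pi_1(\Sigma,*)$. The \emph{local model} on $\Delta_j$ is the restriction of $\mathbb P(E,\delta)$, together with its horizontal reduction to $G$ outside the pole.

A \emph{datum} $\sigma$ is a flat $G$-bundle on $\Sigma$ with a frame at $*$ and an isomorphism with the local model along each $\partial\Delta_j$. Its monodromy is denoted by $\rho=\rho_\sigma:\pi\to G$. The data form the affine variety of solutions $(A_i,B_i,C_j)\in G^{2g+n}$ of
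\begin{equation}\label{rel}
\prod_{i=1}^g[A_i,B_i]\prod_{j=1}^nC_jM_jC_j^{-1}=1,
\end{equation}
where the $M_j$ are the monodromies of the local models. This variety is smooth on the open set where $\g^\pi=0$. There its tangent space, modulo changes of frame, is $\Coh^1(\Sigma,\partial\Sigma;\g)=\Coh^1(\pi,\g)^*$.

Gluing in the local models gives a connection $P_\sigma$ on $(X,D)$, which depends holomorphically on $\sigma$. One can also transport $\sigma$ to another curve by an oriented diffeomorphism that is holomorphic near $D$, and glue there. The connections so obtained make up the leaf of $P_\sigma$. In particular, the mapping class group $\Gamma$ of $\Sigma$, relative to $\partial\Sigma$ and $*$, acts algebraically on the data without changing the leaf.

Let $\sigma_0$ be the datum of $\delta$. Let $R$ be the union of those connected components of the locus $\g^\pi=0$ that meet $\Gamma\sigma_0$. We define $\M(\delta)$ to be the union of the leaves of the $P_\sigma$ with $\sigma\in R$. The component of $\sigma_0$ alone gives the same set.

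Every $\sigma\in R$ lifts to a linear datum, with local models $(E,\delta)|_{\Delta_j}$. Indeed, after lifting to $\GL_r$, the left side of \eqref{rel} is an $r$-th root of unity. It is locally constant in $\sigma$ and equals $1$ on $\Gamma\sigma_0$.

\subsection{The Zariski closure of a leaf}

Let $\Z\subset\M$ be the Zariski closure of the leaf of $P_{\sigma_0}$. Consider the closed analytic subset
$$R_\Z=\{\sigma\in R\mid P_\sigma\in\Z\}.$$

\begin{lemma}\label{leaves}
The set $\Z$ is a union of leaves.
\end{lemma}

\begin{proof}
Isomonodromy is algebraic to every finite order (compare \cite{Si}). Indeed, two infinitesimal extensions of a family of pointed curves are Zariski locally isomorphic. The local isomorphisms differ by exponentials of nilpotent logarithmic vector fields $\xi$, and $\exp(\nabla_\xi)$ lifts these to the bundle. So for each $m$, the points whose leaf lies in $\Z$ to order $m$ form a Zariski closed set. Since $\Par$ is connected, the intersection of these sets consists of the points whose whole leaf lies in $\Z$. It contains the leaf of $P_{\sigma_0}$, so it equals $\Z$.
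\end{proof}

\begin{lemma}\label{finite}
The set $R_\Z$ is the union of the images of finitely many connected complex manifolds under holomorphic maps to $R$.
\end{lemma}

\begin{proof}
Linear connections on $(X,D)$ with the same residue eigenvalues as $\delta$ form a bounded family. This is because a gap larger than $2g-2+n$ between Harder--Narasimhan slopes yields an invariant subbundle, and the residues allow only finitely many degrees for it.

Fix a large integer $\ell$. A scheme $S$ of finite type parametrizes these connections together with a frame at $*$ and, at each pole, an isomorphism to order $\ell$ with the linear local model. As $\ell$ exceeds all integer differences of residue eigenvalues, such an isomorphism extends uniquely to a convergent one, holomorphically in parameters. This gives a holomorphic surjection from $S$ to the variety of linear data.

Since $G$ is reductive, it is the stabilizer of a vector $v$ in a representation of $\PGL_r$. A point of $S$ gives a datum with values in $G$ exactly when the associated bundle has a horizontal meromorphic section that equals $v$ at $*$, and agrees near each pole with the section defining the reduction of the local model. Horizontal sections have poles of bounded order and are determined by a jet of bounded order. So this condition is constructible on $S$. Impose also that the projectivized connection lie in $\Z$, and divide the resulting set into finitely many smooth connected varieties. In each of them, the preimage of $R$ is the complement of a closed analytic subset, so it is connected or empty.
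\end{proof}

\section{Connections near a nodal curve}\label{s:nodal}

\subsection{Twisting along a simple loop}

Let $y\in\pi$ be a nonseparating simple loop. Let $A_y$ be the Zariski closure of the group generated by $\rho_\sigma(y)$, and let $\fa_y$ be its Lie algebra. For $h\in A_y$, cutting along $y$ and regluing by $h$ gives a datum $\sigma^{y,h}$. When $h$ is a power of $\rho_\sigma(y)$, this is the effect of a power of the Dehn twist.

\begin{proposition}\label{twist}
If $\sigma\in R_\Z$, then $P_{\sigma^{y,h}}\in\Z$ for all $h\in A_y$.
\end{proposition}

\begin{proof}
Lift $\sigma$ to a linear datum, with monodromy $M$ along $y$. The Zariski closure $H\subset\C[M]^\times$ of the powers of $M$ surjects onto $A_y$. Write $M=\exp(-2\pi iA_0)$, where $A_0\in\C[M]$ has eigenvalues with real parts in an open interval $(a,a+1)$. Put $A=A_0-a$.

Cut along $y$, cap the two new boundary circles with discs, and choose a complex structure that is the given one near $D$. We get a curve $X'$ of genus $g-1$, with coordinates $z$ and $w$ on the caps. Extend the connection logarithmically over the caps, using frames $e$ and $f$ such that a fixed horizontal frame along $y$ is $ez^{-A_0}$ on one side and $fw^{A_0-1}$ on the other. Thus
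\begin{equation}\label{frames}
\nabla e=eA_0\frac{dz}z,\qquad \nabla f=f(1-A_0)\frac{dw}w .
\end{equation}

Let $\mathcal B$ be a small neighborhood of the origin in the space of $(q,B,B')\in\C\times\C[M]^2$ with $BB'=q$. Over $\mathcal B$ consider the curves obtained from $X'$ by the plumbing $zw=q$. On the neck, take the sheaf generated by $e$ and $f$ with the relations
$$ew=fB',\qquad fz=eB .$$
We have
$$\begin{pmatrix}w&-B\\-B'&z\end{pmatrix}\begin{pmatrix}z&B\\B'&w\end{pmatrix}=(zw-q)\,\mathrm{Id}.$$
So on the product of $\mathcal B$ with the bidisc, the sheaf is the cokernel of a fiberwise injective map of free sheaves. It is therefore flat over $\mathcal B$. It is free on $e$ where $z\neq0$ and free on $f$ where $w\ne0$, so it glues to our bundle outside the neck. The formulas \eqref{frames} respect the relations. They define a relative connection with values in the dualizing sheaf twisted by $D$.

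For $q\neq0$ we have $ez^{-A_0}=fw^{A_0-1}q^{1-A_0}B^{-1}$. Hence for $h\in H$ and small $q>0$, the projective connection over
$$p(q,h)=(q,\;q^{1-A}h^{-1},\;q^Ah)$$
lies on the leaf of $P_{\sigma^{y,h}}$. By the choice of $A$, the point $p(q,h)$ tends to the origin as $q\to0$.

Stable pointed curves with a flat family of sheaves are locally parametrized by Hilbert and Quot schemes. Connections on such a family are splittings of the jet sequence, so they are parametrized by a relatively affine scheme. These schemes also represent the corresponding analytic functors. After shrinking $\mathcal B$, our family is thus the pullback of an algebraic family by a holomorphic map. In the base of that algebraic family, take the Zariski closure of the preimage of $\Z$, and pull back its equations. We obtain convergent power series $\Phi_1,\dots,\Phi_s$ in $(q,B,B')$ whose common zeros in $\mathcal B\cap\{q\ne0\}$ are exactly the points mapping to $\Z$.

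Put $q=e^{-\tau}$. Each coordinate of $p(q,h)$ is a finite sum of terms $c(h)\tau^ie^{-\lambda\tau}$, with $c$ regular on $H$ and $\mathrm{Re}\,\lambda>0$. Substituting into one of the series $\Phi$ gives
$$\Phi(p(e^{-\tau},h))=\sum_\lambda c_\lambda(\tau,h)e^{-\lambda\tau}.$$
For fixed $h$ and large $\tau$, the fully expanded series converges absolutely. Only finitely many of its terms have $\mathrm{Re}\,\lambda$ below a given bound. So $c_\lambda$ is polynomial in $\tau$ and regular in $h$, and the series is also an asymptotic expansion as $\tau\to+\infty$.

If $h$ is a power of $M$, the left side vanishes for large $\tau$, by Lemma \ref{leaves}. By uniqueness of asymptotic expansions, all $c_\lambda(\tau,h)$ vanish for these $h$. They then vanish for all $h\in H$. Thus $\Z$ meets the leaf of $P_{\sigma^{y,h}}$, and Lemma \ref{leaves} completes the proof.
\end{proof}

\subsection{Bundles with prescribed local models}

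The next statement is needed only for Theorem \ref{thm2}. A degeneration allows us to include resonant residues.

\begin{proposition}\label{dominant}
Let $G=\PGL_r$ and $g\geq3$. Then $\M(\delta)$ has Zariski dense image in the stack of $n$-pointed curves with a projectivized bundle of rank $r$ and degree $\deg E$.
\end{proposition}

\begin{proof}
We first check that the variety of linear solutions of \eqref{rel} with $A_i,B_i\in\mathrm{SL}_r$ is irreducible. The sum of $\chi(1)^{2-2g}$ over the nontrivial irreducible characters of $\mathrm{SL}_r(\mathbb F_q)$ tends to $0$ as $q\to\infty$ \cite{LS}. By the Frobenius formula, every element of this group is therefore a product of $g$ commutators in $(1+o(1))q^{(2g-1)(r^2-1)}$ ways. By the Lang--Weil estimate, our variety has just one component of at least the expected dimension. Every component has at least that dimension, so it is irreducible.

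Hence $R$ is dense among the liftable data. It now suffices to show that the linear connections with the local models of $\delta$ dominate the irreducible stack of pointed curves with a bundle of rank $r$ and degree $\deg E$.

On $\mathbb P^1$ choose a connection having these local models at $n$ points, and further logarithmic poles at $0$ and $\infty$ whose monodromies have distinct eigenvalues. By Plemelj's argument \cite{AB}, a modification at $\infty$ makes the bundle trivial and keeps the connection logarithmic. The bundle stays trivial under small isomonodromic motions of the $n$ points. The residues $S_0,S_\infty$ are nonresonant, and $\mathrm{tr}\,S_0+\mathrm{tr}\,S_\infty=\deg E$.

Take a curve $X'$ of genus $g-1$ and a stable bundle of degree $\deg E$ on it, with frames at two points. This bundle has a connection with residues $-S_0,-S_\infty$ at these points, because for a simple bundle the only obstruction is the trace relation. Attach $\mathbb P^1$ to $X'$ at the two points. Near each node, the connections on the two branches have normal forms $d+S\,dz/z$ and $d-S\,dw/w$. They therefore glue on the plumbed curves $zw=q$.

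All these choices can be made locally holomorphic in the parameters. The parameters account for all deformations of the pointed components, of the bundles on them and of the gluings, and for the smoothings of both nodes. So the map to the smooth stack of bundles on pointed nodal curves is a submersion. Its image contains a nonempty analytic open set of bundles on smooth curves.
\end{proof}

\section{Orbits of the mapping class group}\label{s:orbits}

In this section $g\geq200r^2$ and $\varepsilon=1/45$. Let $Y$ be the Zariski closure of $\Gamma\sigma_0$ in $R$. Its components are permuted transitively by $\Gamma$. Pushing $*$ along a loop changes the frame by the monodromy of that loop, so $Y$ is invariant under $G$.

Fix a countable algebraically closed field $\Bbbk\subset\C$ over which $G$, the $M_j$ and $\sigma_0$ are defined. A point of an irreducible $\Bbbk$-variety is \emph{generic} if it lies in no proper closed $\Bbbk$-subvariety. At a generic point of a component of $Y$, the group $\rho(\pi)$ is Zariski dense in $G$, since this is true at a specialization.

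Let $N_\sigma\subset Z^1(\pi,\g)$ be the space of cocycles $u$ such that $u(y)\perp\fa_y$ for every nonseparating simple loop $y$. The goal of this section is the following.

\begin{theorem}\label{span}
If $\sigma$ is a generic point of a component of $Y$, then $N_\sigma$ consists of coboundaries.
\end{theorem}

\subsection{Averaging over the components}

The group $\mathrm{Aut}(\C/\Bbbk)$ is transitive on the generic points of a component. All the numbers and conditions considered below are invariant under this group, so they depend only on the component. We write $\Av$ and $\Prob$ for expectation and probability under the uniform measure on the components of $Y$. Both are $\Gamma$-invariant.

Choose generators $a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_n$ of $\pi$ that are simple loops meeting only at $*$, with $c_j$ surrounding $\Delta_j$. We require their initial and final ends to occur in the cyclic order
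$$a_1^-,b_1^-,a_1^+,b_1^+,\ \dots,\ a_g^-,b_g^-,a_g^+,b_g^+,\ c_1^-,c_1^+,\ \dots,\ c_n^-,c_n^+ .$$
Let $\pi_k$ be generated by $a_1,b_1,\dots,a_k,b_k$, and let $\pi^k$ be generated by the remaining letters. The latter fill a subsurface of genus $g-k$ with $*$ on its boundary. Let $\Gamma_k\subset\Gamma$ be the group of mapping classes supported on this subsurface.

We use the change of coordinates principle in the following form. Consider tuples of simple loops that meet only at $*$ and are independent in $\Coh_1(X,\mathbb Z/2)$. Such a tuple has connected complement. So two of them lie in the same $\Gamma$-orbit as soon as their ends have the same cyclic order.

A \emph{subproduct} is the ordered product of a subset of the generators. It is represented by a simple loop. By the principle, every subproduct of the letters of $\pi^k$ that involves some $a_i$ or $b_i$ lies in the $\Gamma_k$-orbit of $a_{k+1}$.

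\begin{lemma}\label{subgroup}
Let $k\leq g-2$. Suppose that $H_\sigma\subset\pi$ is either empty or a subgroup, and depends $\Gamma_k$-equivariantly on $\sigma$. Then
$$\Prob(\pi^k\not\subset H)\leq\tfrac52\,\Prob(a_{k+1}\notin H).$$
\end{lemma}

\begin{proof}
If $\pi^k\not\subset H$, then at least half of the subproducts of the letters of $\pi^k$ lie outside $H$. Indeed, when $H$ is a subgroup, pair the subproducts according to the presence of the first letter not in $H$; the two members of a pair cannot both lie in $H$. At most $1/16$ of the subproducts involve no $a_i$ or $b_i$. Each of the others lies outside $H$ with the same probability as $a_{k+1}$. Since $\frac12-\frac1{16}\geq\frac25$, the lemma follows.
\end{proof}

\begin{lemma}\label{cobound}
Let $j\leq g-2$, and let $\mathcal E$ be a $\Gamma_j$-invariant event. On $\mathcal E$, suppose given $\Gamma_j$-equivariantly a $G$-module $W$ with $W^{\pi_j}=0$ and a subspace $N\subset Z^1(\pi,W)$. Assume that with probability at least $1-\eta$, the event $\mathcal E$ holds and $N$ restricts to coboundaries on $\pi_{j+1}$. Then with probability at least $1-\frac52\eta$, the event $\mathcal E$ holds and $N$ consists of coboundaries.
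\end{lemma}

\begin{proof}
On $\mathcal E$, let $H$ be the set of $y\in\pi$ such that each $u\in N$ is a coboundary on $\langle\pi_j,y\rangle$. Outside $\mathcal E$, let $H$ be empty. On $\pi_j$, a cocycle is the coboundary of at most one vector. So $H$ is empty or a subgroup containing $\pi_j$. Apply Lemma \ref{subgroup}.
\end{proof}

\subsection{Finite orbits and generic elements}

Landesman and Litt proved the following \cite[Theorem 1.2.1]{LL2}. On a possibly punctured surface of genus $g'$, a complex representation of rank less than $\sqrt{g'+1}$ has finite image if its conjugacy class has finite orbit under the mapping class group. No semisimplicity is assumed.

\begin{lemma}\label{LL}
Let $Q$ be an algebraic quotient of a group lying between $G^0$ and $G$, or a subgroup of the affine group of $\fz$. On a surface of genus at least $r^2$, a representation into $Q$ whose conjugacy class has finite orbit has finite image.
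\end{lemma}

\begin{proof}
As $\dim\fz<r$, the affine group of $\fz$ embeds in $\GL_r$. This settles the second case. In the first case, add a puncture to make the fundamental group free.

Let $\fs'\subset\fs$ be the ideal that maps isomorphically onto the semisimple part of $\mathrm{Lie}\,Q$. The group $Q$ acts on the subalgebra $\mathcal A\cong\prod\mathrm{Mat}_{d_i}$ of $\mathrm{End}(\C^r)$ generated by $\fs'$, and $\sum d_i\leq r$. The group $\mathrm{Aut}(\mathcal A)$ has a finite cover contained in $\GL_r$, generated by $\prod\mathrm{SL}_{d_i}$ and the permutations of blocks of equal size. A lift of our representation to this cover again has finite orbit. So the image in $\mathrm{Aut}(\mathcal A)$ is finite.

It remains to treat $Q/[Q^0,Q^0]$, whose identity component is a torus $T$ of dimension less than $r$. Every abstract homomorphism $\C^*\to\C$ induces an equivariant homomorphism $T\to\mathrm{Lie}\,T$. This extends to a homomorphism from $Q/[Q^0,Q^0]$ to the affine group of $\mathrm{Lie}\,T$, since $\Coh^2$ of a finite group with coefficients in a complex representation vanishes. All the resulting affine representations have finite image. So the image of our representation meets $T$ in a finitely generated torsion group, which is finite.
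\end{proof}

\begin{lemma}\label{generic}
If $\rho(y)$ is a generic point of a component of $G$, then $\fa_y=\g^y$. Moreover, no nonzero ideal of $\fs$ is orthogonal to $\g^y$.
\end{lemma}

\begin{proof}
Put $x=\rho(y)$. The semisimple elements of $G$ form a constructible set. It contains a maximal compact subgroup, so it is Zariski dense. Hence $x$ is semisimple and its centralizer is reductive.

Let $C$ be a torus in this centralizer, defined over the algebraic closure $\Bbbk'$ of $\Bbbk(x)$, and let $c\in C$ be generic over $\Bbbk'$. No nontrivial character of $C$ takes a value in $\Bbbk'$ at $c$. So $(x,c)$ generates a dense subgroup of $A_y\times C$, and $xc$ generates a dense subgroup of $A_yC$. But $xc$ is again generic over $\Bbbk$, so $\dim A_yC=\dim A_y$. Thus $C\subset A_y$. The Lie algebras of such tori span $\g^y$, which proves the first claim.

Given a simple ideal of $\fs$, the least power of $x$ preserving it fixes a nonzero vector in it \cite{BM}. The sum of the $x$-orbit of this vector lies in $\g^y$ and is not orthogonal to the ideal.
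\end{proof}

\subsection{Restriction to a subsurface}

Call a subgroup of $\pi$ \emph{full} if it has no nonzero invariant in $\slr$ and the Zariski closure of its image contains $G^0$.

\begin{proposition}\label{full}
There is $j<100r^2$ such that $\pi_j$ is full with probability at least $1-\frac{35}4\varepsilon$.
\end{proposition}

\begin{proof}
Let $\fh_j$ be the Lie algebra of the Zariski closure of $\rho(\pi_j)$. The integers $\dim\fh_j+\mathrm{codim}\,\slr^{\pi_j}$ are nondecreasing in $j$ and lie between $0$ and $2r^2$. So for some $j<100r^2$ we have, with probability at least $1-\varepsilon$,
\begin{equation}\label{stab}
\fh_j=\fh_{j+1},\qquad \slr^{\pi_j}=\slr^{\pi_{j+1}}.
\end{equation}
Apply Lemma \ref{subgroup} to the group of elements that normalize $\fh_j$ and fix $\slr^{\pi_j}$ pointwise. This group contains $\pi_j$. So the event $\mathcal E$ that $\fh_j$ is $G$-invariant and $\slr^{\pi_j}=0$ has probability at least $1-\frac52\varepsilon$.

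On $\mathcal E$, let $Q$ be the quotient of $G$ by the connected subgroup with Lie algebra $\fh_j$. This normal subgroup is defined over $\Bbbk$, so it depends only on the component. Let $N\subset Z^1(\pi,\g/\fh_j)$ be the image of the tangent space of $Y$. If \eqref{stab} holds as well, then $\pi_{j+1}\to Q$ factors through a fixed finite group on the whole component. In that case $N$ restricts to coboundaries on $\pi_{j+1}$. By Lemma \ref{cobound} with $\eta=\frac72\varepsilon$, with probability at least $1-\frac{35}4\varepsilon$ the event $\mathcal E$ holds and $N$ consists of coboundaries.

For such a component, the image in $\mathrm{Hom}(\pi,Q)$ has a dense $Q^0$-orbit, namely that of the generic point. This orbit is preserved by the stabilizer of the component, which has finite index in $\Gamma$. By Lemma \ref{LL}, the image of $\pi$ in $Q$ is finite. It is also Zariski dense, so $\fh_j=\g$.
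\end{proof}

\subsection{Proof of Theorem \ref{span}}

The space $N_\sigma$ depends equivariantly on $\sigma$ under $\mathrm{Aut}(\C/\Bbbk)$. So at the generic points of a component of $Y$, it is the fiber of a vector bundle defined over $\Bbbk$ on a dense open set. Let $Y'$ be the closure of the union of these bundles in the variety of pairs $(\sigma,u)$ with $u\in Z^1(\pi,\g)$. It is $\Gamma$-invariant, and its components correspond to those of $Y$. Lemma \ref{subgroup} applies to it without change.

We work at a generic point $(\sigma,u)$. It defines a homomorphism
$$\rho_u=(u,\rho):\pi\longrightarrow L=\g\rtimes G.$$
Write $\mathrm{Lie}\,L=\g'\oplus\g$, where $\g'=\fz'\oplus\fs'$ is the abelian normal copy of $\g$. By right translation, tangent vectors to $Y'$ give a space of cocycles $T'\subset Z^1(\pi,\mathrm{Lie}\,L)$. Put
$$V_k(y)=\{v(y)\mid v\in T',\ v|_{\pi_k}=0\},\qquad d_k=\Av\dim V_k(a_{k+1}).$$
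Since $V_{k+1}(a_{k+2})\subset V_k(a_{k+2})$, the sequence $d_k$ is nonincreasing.

\smallskip
\emph{Step 1: choice of a subsurface.} There are at most $r$ weights of $\fz$ on $\C^r$, and they span $\fz^*$. Every full subgroup permutes them transitively. Call an index $k$ \emph{bad} if none of the loops $a_ia_{i+1}\cdots a_{k+1}$, $1\leq i\leq k+1$, fixes a weight. Given a weight $\chi$ and a bad $k$, the weight $(a_1\cdots a_{k+1})^{-1}\chi$ differs from $(a_1\cdots a_i)^{-1}\chi$ for all $0\leq i\leq k$. So there are at most $r-1$ bad indices. Therefore
$$\sum_{0\leq k<100r^2}\bigl(d_k-d_{k+1}+\Prob(k\text{ is bad})\bigr)\leq2(r^2-1)+r-1\leq100r^2\varepsilon .$$
Fix $k<100r^2$ with $d_k-d_{k+1}\leq\varepsilon$ and $\Prob(k\text{ is bad})\leq\varepsilon$.

\smallskip
\emph{Step 2: an invariant subspace.} Write $V=V_k$ and $\alpha_i=a_{k+i}$. The pairs $(v(\alpha_1),v(\alpha_2))$, for $v\in T'$ vanishing on $\pi_k$, form a subspace of $V(\alpha_1)\oplus V(\alpha_2)$. This subspace surjects onto the first summand and contains $0\oplus V_{k+1}(\alpha_2)$. Its image under $(v_1,v_2)\mapsto v_1+\alpha_1v_2$ is $V(\alpha_1\alpha_2)$. Hence
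$$\dim\bigl(V(\alpha_1)+\alpha_1V(\alpha_2)\bigr)\leq\dim V(\alpha_1\alpha_2)+\dim V(\alpha_2)-\dim V_{k+1}(\alpha_2).$$
The right side has expectation at most $d_k+\varepsilon$, while both summands on the left have expected dimension $d_k$. So each of the two inclusions between $V(\alpha_1)$ and $\alpha_1V(\alpha_2)$ fails with probability at most $\varepsilon$. By change of coordinates, the same is true for the pairs $(\alpha_1,\alpha_3)$ and $(\alpha_2,\alpha_3)$.

Put $F=\alpha_1^{-1}V(\alpha_1)$. With probability at least $1-3\varepsilon$ we have
$$\alpha_2F\subset\alpha_2V(\alpha_3)\subset V(\alpha_2)\subset F.$$
The elements $y\in\pi$ with $yF=F$ and $V(y)\subset F$ form a subgroup, which depends $\Gamma_{k+1}$-equivariantly on $(\sigma,u)$. By Lemma \ref{subgroup}, with probability at least $1-\frac{15}2\varepsilon$ we have
\begin{equation}\label{inv}
yF=F\quad\text{and}\quad V(y)\subset F\qquad\text{for all }y\in\pi^{k+1}.
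\end{equation}

Take $j$ as in Proposition \ref{full}, and note that $k+j+2\leq g$. With probability at least $1-\frac{69}4\varepsilon$, the index $k$ is not bad, \eqref{inv} holds, and the first $j$ handles of $\pi^{k+1}$ generate a full subgroup. In Steps 3 and 4 we fix a component with these three properties.

\smallskip
\emph{Step 3: the projection $\overline F$ of $F$ to $\g$ is all of $\g$.} Let $\Gamma'\subset\Gamma_{k+1}$ be the stabilizer of the component. The restriction of $\rho_u$ to $\pi_k$ is constant along the $\Gamma'$-orbit of $(\sigma,u)$. An orbit closure is smooth at the points of the orbit, and an equivariant map between orbit closures is a submersion there. So \eqref{inv} has the following consequence.

\begin{itemize}
\item[$(\dagger)$] Let $L'$ be the Zariski closure of $\rho_u(\pi^{k+1})$, and let $Q$ be an algebraic quotient of $L'$. The cocycles tangent to the $\Gamma'$-orbit closure of $\pi^{k+1}\to Q$ take values in the image of $F\cap\mathrm{Lie}\,L'$. If this image is zero, the orbit is finite.
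\end{itemize}

The subsurface carrying $\pi^{k+1}$ has genus at least $r^2$, so Lemma \ref{LL} applies to it. The Zariski closure $G'$ of $\rho(\pi^{k+1})$ contains $G^0$ and preserves $\overline F$. Thus $\overline F$ is the sum of an ideal of $\fs$ and a subspace of $\fz$. Apply $(\dagger)$ and Lemma \ref{LL} to the quotient of $G'$ by the connected subgroup with Lie algebra $\overline F+\fz$. We find that this quotient is finite, so $\fs\subset\overline F$.

Next take $Q=G'/[G^0,G^0]$, whose identity component is a torus $T$. The orbit of $\pi^{k+1}\to Q$ lies in a coset of a finitely generated subgroup of a power of $T$. By Laurent's theorem \cite{Lau}, the Zariski closure of any subset of such a coset is a finite union of cosets of subtori. The coset through our representation corresponds to a subtorus of $Z^1(\pi^{k+1},T)$. The values of its elements generate a $G'$-invariant subtorus $T_1\subset T$, and $\mathrm{Lie}\,T_1\subset\overline F$ by $(\dagger)$. The induced representation into $Q/T_1$ has finite orbit. Lemma \ref{LL} gives $T_1=T$, so $\overline F=\g$.

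\smallskip
\emph{Step 4: $u$ is a coboundary on $\pi^{k+1}$.} Choose $y=a_i\cdots a_{k+1}$ fixing a weight $\chi$. It is a nonseparating simple loop, and $V(y)=yF$. By Step 3, $\rho(y)$ is generic in a component of $G$. By Lemma \ref{generic} and the definition of $N_\sigma$, we have
\begin{equation}\label{constraint}
u(y)\in(\g^y)^\perp=(y-1)\g
\end{equation}
on a dense open subset of our component of $Y'$.

The projection $\mathrm{Lie}\,L\to\fz'$ is $L$-equivariant. By \eqref{constraint}, $\chi$ vanishes identically on the $\fz$-component of $u(y)$. Differentiating, $\chi$ vanishes on the image of $yF$ in $\fz'$, and hence on the image of $F$. The latter is stable under $\pi^{k+1}$, which is transitive on the weights. So it is zero. Now $(\dagger)$ and Lemma \ref{LL} show that the affine action of $\pi^{k+1}$ on $\fz$ defined by $\rho_u$ has finite image. Thus the $\fz$-component of $u$ is a coboundary on $\pi^{k+1}$.

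The space $J=F\cap\g'$ lies in $\fs'$ and is $G^0$-invariant, so it corresponds to an ideal of $\fs$. Elements of $yJ$ are variations of $u(y)$ with $\rho(y)$ fixed to first order. Condition \eqref{constraint} defines a vector subbundle over an open subset of $G$, so $yJ\perp\g^y$. Lemma \ref{generic} gives $J=0$.

Hence $F$ is the graph of a linear map $\lambda:\g\to\g'$. An element $x\in\pi$ acts on $\mathrm{Lie}\,L$ by $(v,\xi)\mapsto(xv+[u(x),x\xi],\,x\xi)$. The invariance of $F$ therefore reads
$$\mathrm{ad}\,u(x)=\lambda-x\lambda x^{-1}\qquad(x\in\pi^{k+1}).$$
Applying a $G$-equivariant projection $\mathrm{End}(\g)\to\mathrm{ad}\,\fs$, we see that the $\fs$-component of $u$ is also a coboundary on $\pi^{k+1}$. The generic $u$ span $N_\sigma$, so all of $N_\sigma$ restricts to coboundaries on $\pi^{k+1}$.

\smallskip
\emph{Step 5: conclusion.} An element of $\Gamma$ carries the first $j+1$ handles of $\pi^{k+1}$ to those of $\pi$. So with probability at least $1-\frac{69}4\varepsilon$, we have $\g^{\pi_j}=0$ and $N_\sigma$ restricts to coboundaries on $\pi_{j+1}$. Since $\frac52\cdot\frac{69}4\varepsilon<1$, Lemma \ref{cobound} gives a component on which $N_\sigma$ consists of coboundaries. As $\Gamma$ is transitive on the components, this holds on all of them. \qed

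\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $\xi\in\fa_y$, the tangent vector of the curve $s\mapsto\sigma^{y,\exp(s\xi)}$ is Poincar\'e dual to the cycle $y\otimes\xi$ (see \cite{Go}). Its pairing with a cocycle $u$ is $\pm\,\mathrm{tr}(\xi\,u(y))$. So if $N_\sigma$ consists of coboundaries, these vectors and the changes of frame span the tangent space of $R$ at $\sigma$.

All these vectors are tangent to $Y$, because $Y$ is Zariski closed and invariant under $G$ and the Dehn twists. Theorem \ref{span} therefore gives $Y=R$. In particular, $N_\sigma$ consists of coboundaries at every generic point of a component of $R$.

Fix a component $R_1$ of $R$. The set $R_\Z$ contains $\Gamma\sigma_0$, so it is Zariski dense in $R$. Hence one of the connected manifolds of Lemma \ref{finite} has Zariski dense image in $R_1$. There are only countably many $\Bbbk$-subvarieties. By Baire's theorem, $R_\Z$ thus contains a generic point of $R_1$. Apply Baire's theorem again, on an irreducible analytic component of $R_\Z$ through this point. We obtain a generic point $\sigma$ of $R_1$ that is a smooth point of $R_\Z$.

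By Proposition \ref{twist}, all the vectors above are tangent to $R_\Z$ at $\sigma$. So $R_\Z$ contains a neighborhood of $\sigma$ in $R_1$. Being closed and analytic, it contains $R_1$. Thus $R_\Z=R$, and Lemma \ref{leaves} gives $\M(\delta)\subset\Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Combine Theorem \ref{thm1} with Proposition \ref{dominant}.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

The orthogonal case rests on the following statement about a fixed curve.

\begin{proposition}\label{orth}
Let $g\geq2$ and $r\geq3$. A general $\mathrm{PSO}_r$-bundle on $X$, of any topological type, induces a very stable bundle of rank $r$.
\end{proposition}

\begin{proof}
Represent the bundle by a vector bundle $E$ with a nondegenerate symmetric form valued in a line bundle $\Lambda$. The traceless endomorphisms split as $\fk\oplus\fp$, the skew-adjoint and self-adjoint parts. For a general bundle, $\Coh^0(\fk)=0$. For a subquotient $U$ of $E$, put $d(U)=\deg U-\frac12\mathrm{rk}\,U\deg\Lambda$.

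Suppose that the general $E$ has a nonzero nilpotent Higgs field $\theta$. Saturating the weight filtration of $\theta$ at the generic point of $X$ gives subbundles $E_{\geq i}$ with $\theta(E_{\geq i})\subset E_{\geq i+2}\otimes\KX$. Choose $(E,\theta)$ general in a dominating family on which these subbundles have constant ranks and degrees. By generic smoothness, $\theta$ and its filtration extend along every first order deformation in $\Coh^1(\fk)$.

Since $\theta$ is orthogonal to the endomorphisms that preserve the filtration, it annihilates $\Coh^1(\fk)$. By Serre duality, $\theta\in\Coh^0(\fp\otimes\KX)$. The filtration is then self-dual, and it induces filtrations of $\fk$ and $\fp$. Denote the graded pieces by $E_i$, $\fk_i$ and $\fp_i$.

First order deformations of the filtered orthogonal bundle together with $\theta$ are given by $\mathbb H^1$ of the complex
$$\mathrm{ad}\,\theta:\ \fk_{\geq0}\longrightarrow\fp_{\geq2}\otimes\KX .$$
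Here $\mathbb H^0=0$. The map is generically surjective by $\mathfrak{sl}_2$-theory, so $\mathbb H^2=0$. The space $\mathbb H^1$ surjects onto $\Coh^1(\fk)$, and rescaling $\theta$ gives a nonzero element of the kernel. Since $\fk/\fk_{\geq0}=\fk_{\geq1}^*$, it follows that
$$\chi(\fp_{\geq2}\otimes\KX)-\chi(\fk_{\geq1}\otimes\KX)\geq1 .$$

For odd $m$ we have $\fk_m\cong\fp_m$. The generic isomorphism $\mathrm{ad}\,\theta:\fk_{-1}\cong\fp_1^*\to\fp_1\otimes\KX$ and Serre duality give $\chi(\fp_1\otimes\KX)\geq0$. For $m=2i>0$, the bundles $\fp_m$ and $\fk_m$ differ only in the summands $\mathrm{Sym}^2E_i\otimes\Lambda^{-1}$ and $\bigwedge^2E_i\otimes\Lambda^{-1}$. Let $U=E_{\geq1}$, an isotropic subbundle of rank $u$ with $1\leq u\leq r/2$. We obtain
\begin{equation}\label{lower}
2d(U)+u(g-1)=\chi(\fp_{\geq1}\otimes\KX)-\chi(\fk_{\geq1}\otimes\KX)\geq1 .
\end{equation}

Let $\mathfrak q\subset\fk$ be the stabilizer of $U$. As $U$ extends along all deformations, the surjection $\Coh^1(\fk)\to\Coh^1(\fk/\mathfrak q)$ is zero. Hence $\chi(\fk/\mathfrak q)\geq0$. The graded pieces of $\fk/\mathfrak q$ are $\mathrm{Hom}(U,U^\perp/U)$ and $\bigwedge^2U^*\otimes\Lambda$. Therefore
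$$-2(r-u-1)\,d(U)\geq u(2r-3u-1)(g-1)\geq u(r-u-1)(g-1).$$
Since $r-u-1>0$, this contradicts \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The first assertion follows from Theorem \ref{thm1} and the openness of very stability. The case $G=\PGL_r$ follows from Theorem \ref{thm2} and \cite{La}.

Let $D=\emptyset$. If $G$ is connected, it is semisimple. The representations of $\pi$ into $G$ of a given topological type then form an irreducible variety \cite{Li}. A general $G$-bundle is stable, so it admits a flat connection \cite{Ra}. This proves (1). Part (2) follows from (1) and Proposition \ref{orth}.

For (3), each listed group has a submodule $W\subset\slr$ whose ring of invariants is generated in degrees $e_i\geq2$ with $\sum(2e_i-1)<\dim W$. For $\mathrm{Sp}_{2m}$, take the traceless self-adjoint matrices, of dimension $2m^2-m-1$, with degrees $2,\dots,m$. For $\mathrm G_2$ and $\mathrm{Spin}_{2m+1}$, take the modules of dimensions $7$ and $2m+1$, with the single degree $2$. For $\mathrm F_4$, take the module of dimension $26$, with degrees $2$ and $3$.

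By Riemann--Roch, the Higgs fields on $E_t$ with values in $W$ form a space of dimension at least $(g-1)\dim W$. The vanishing of the invariants imposes $(g-1)\sum(2e_i-1)$ homogeneous equations, so there is a nonzero solution. It is nilpotent, because the coefficients of the characteristic polynomial are invariants. This argument is valid for every $g\geq2$.
\end{proof}

When $D=\emptyset$ and $r\leq4$, Theorem \ref{thm3} covers every connected irreducible $G$: very stability fails exactly for symplectic monodromy in rank four. For other groups, Theorem \ref{thm1} still determines the closure of the leaf. However, the proof of Proposition \ref{orth} is special to a symmetric pair, and we do not know in general whether this closure contains a very stable bundle.

\end{document}
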